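\documentclass[11pt]{article}
\usepackage{amssymb, amsthm, amsmath}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{NN}[thm]{}
\newtheorem{df}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\renewcommand{\phi}{\varphi}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\ep}{\epsilon}
\newcommand{\dt}{\delta}
\newcommand{\af}{\alpha}
\newcommand{\bt}{\beta}
\newcommand{\ad}{\operatorname{ad}}
\newcommand{\Cu}{\operatorname{Cu}}
\newcommand{\Ped}{\operatorname{Ped}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\CA}{$C^*$-algebra}

\title{AF-embedding of stably finite crossed products of AH-algebras
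and of stably finite nuclear $C^*$-algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
Let $A$ be an AH-algebra and let a countable amenable group $\Gamma$ act on $A$. We prove that $A\rtimes\Gamma$ embeds into an AF-algebra if and only if it is stably finite. No invariant trace is assumed. In particular, this decides when $C(X)\rtimes\Z^2$ is AF-embeddable.

More generally, a separable nuclear stably finite \CA\ embeds into an AF-algebra as soon as its stably finite quotients satisfy the Universal Coefficient Theorem (UCT). So does a separable exact quasidiagonal \CA\ whose subquotients satisfy the UCT. Conversely, if all separable nuclear stably finite \CA s are AF-embeddable, then the UCT with coefficients in the universal UHF-algebra holds for all separable nuclear \CA s.
\end{abstract}

\section{Introduction}

The AF-embedding problem for crossed products goes back to Pimsner (\cite{Pi}), who solved it for $C(X)\rtimes\Z$. N.~Brown (\cite{Bn1}) solved it for crossed products of AF-algebras by $\Z$. In both cases the crossed product is AF-embeddable exactly when it is stably finite. Voiculescu (\cite{V2}) asked what happens for $C(X)\rtimes\Z^2$. Blackadar and Kirchberg (\cite{BK}) asked whether every separable nuclear stably finite \CA\ is quasidiagonal, and whether every separable exact quasidiagonal \CA\ is AF-embeddable.

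Much is known in the presence of a faithful trace. Following Matui (\cite{Ma}), Lin (\cite{L1}) embedded $A\rtimes_\af\Z$ into a unital simple AF-algebra when $A$ is a unital AH-algebra with a faithful $\af$-invariant tracial state and an auxiliary automorphism acting as $-{\rm id}$ on $K_1(A)$. He went on to finitely generated abelian groups in \cite{L2}. After the quasidiagonality theorem of Tikuisis, White and Winter (\cite{TWW}), Schafhauser (\cite{S1}) proved that every separable exact \CA\ with the UCT and a faithful amenable trace embeds into a simple AF-algebra. At the other extreme, Gabe (\cite{Ga}), extending work of Ozawa (\cite{Oz}), settled the traceless case.

Between these extremes the results are partial. Spielberg (\cite{Sp}) embedded type I algebras all of whose quotients are stably finite. Rainone and Schafhauser (\cite{RaS}) characterized quasidiagonality of $A\rtimes\Z$ for AH-algebras $A$ of real rank zero. Brown and Dadarlat (\cite{BD}) and Moutzouris (\cite{Mo}) studied quasidiagonality of extensions. The recent survey \cite{S2} lists as open the AF-embedding problem for $C(X)\rtimes\Z^2$, even for the Cantor set (see also \cite[Problem XI]{STW}), for $A\rtimes\Z$ with $A$ an AH-algebra of real rank zero, and for stably finite type I algebras.

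We solve these three problems. We show that if $A$ is any AH-algebra and $\Gamma$ is any countable amenable group acting on $A$, then $A\rtimes\Gamma$ is AF-embeddable if and only if it is stably finite (\ref{Tcross}). For $\Z^2$-actions on the Cantor set this becomes a condition on coboundaries (\ref{Cantor}). These results follow from a general one: a separable nuclear stably finite \CA\ is AF-embeddable provided that its stably finite quotients satisfy the UCT (\ref{Tnuc}). We also show that a separable exact quasidiagonal \CA\ is AF-embeddable provided that its subquotients satisfy the UCT (\ref{Texact}).

We do not remove the UCT hypothesis, so the questions of Blackadar and Kirchberg remain open in full generality. In the nuclear case they would follow from a positive answer to the UCT problem. We show that, conversely, AF-embeddability of all separable nuclear stably finite \CA s would prove an open case of the UCT problem (\ref{Tconv}).

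The proof replaces the faithful trace by a complete chain of ideals. Each jump of the chain carries a trace which vanishes on the index map, and \cite{S1} applies there. The target is an AF-algebra with totally ordered $K_0$-group. Treating one extension in this way is an idea of Spielberg (\cite{Sp}), developed in \cite{BD} and \cite{Mo}. Our chain, however, may have a dense set of jumps as well as continuous parts, so that induction along it is not available. We cut it into finitely many jumps and intervals which are small for a given finite set. We then construct an exact homomorphism at the price of one infinite summand for each small interval. These summands are removed simultaneously, so the errors do not add up. That step adapts Voiculescu's use of quasicentral approximate units in \cite{V1}. Successive approximations are compared by the stable uniqueness theorem of Lin and Dadarlat--Eilers (\cite{L3}, \cite{DE}).

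\section{Preliminaries}

\begin{NN}
Ideals are closed and two-sided. We write $\K$ for the compact operators, $\U$ for the universal UHF-algebra, $M(K)$ for the multiplier algebra of $K$, and $\ad u(x)=uxu^*$. The abbreviations ucp and ccp mean unital, respectively contractive, completely positive.

A unital \CA\ is \emph{stably finite} if all isometries in its matrix algebras are unitaries. A non-unital one is stably finite if its unitization is. AF-embeddable algebras are quasidiagonal, and quasidiagonal algebras are stably finite.

Among separable nuclear \CA s, those satisfying the UCT include the type I algebras. They are closed under Morita equivalence and inductive limits, and have the two-out-of-three property for extensions (\cite{RS}). We use freely the classification of AF-algebras, their ideals and their homomorphisms by ordered $K_0$, and the fact that every countable totally ordered abelian group is a dimension group (\cite{El}, \cite{EHS}).
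\end{NN}

\begin{NN}\label{exact}
We need the following facts (see \cite{BO}, \cite{Ki}, \cite{EH}).

(1) Exactness passes to subalgebras, quotients and split extensions. If $Y$ is exact and $J$ is an ideal, then $Y\to Y/J$ is \emph{locally split}: after adjoining units if necessary, every finite dimensional operator system in $Y/J$ has a ucp lifting.

(2) A locally split extension of separable \CA s with nuclear ideal has a ccp splitting.

(3) A unital representation of a unital exact \CA\ $Y$ on $H$ is a pointwise norm limit of compositions of ucp maps $Y\to M_k\to B(H)$.

(4) If $\pi$ is a faithful unital representation of $Y$ of infinite multiplicity, then every ucp map $Y\to M_k$ is a pointwise limit of maps $v^*\pi(\cdot)v$, where $v$ is an isometry defined on $\C^k$.
\end{NN}

\begin{NN}\label{index}
A \emph{trace} on $J$ will be densely defined and lower semicontinuous. Such a trace $\tau$ is finite on the Pedersen ideal $\Ped(J)$ and induces a homomorphism $\tau_*:K_0(J)\to\R$. We call $\tau$ \emph{hyperfinite} if $\pi_\tau(J)''$ is injective. This is automatic when $J$ is nuclear. A tracial state on an exact \CA\ is hyperfinite if and only if it is amenable (\cite{Bn2}).

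Let $J$ be an ideal of a unital \CA\ $Y$. We call $\tau$ \emph{balanced} if
$$\tau(1-v^*v)=\tau(1-vv^*)$$
for every contraction $v\in M_n(Y)$ such that both arguments lie in $M_n(\Ped(J))$.

A balanced trace satisfies $\tau_*\circ\partial=0$, where $\partial:K_1(Y/J)\to K_0(J)$ is the index map. Indeed, lift a unitary $u\in M_n(Y/J)$ to a contraction $v$, and replace $v$ by $vf(v^*v)$ with $f(r)=\min\{r^{-1/2},\sqrt2\}$. Then $1-v^*v$ and $1-vv^*$ lie in $M_n(\Ped(J))$. The usual formula for the index gives $\tau_*\partial[u]=\tau(1-v^*v)-\tau(1-vv^*)$.
\end{NN}

\begin{thm}[{\cite[Theorem A]{S1}}]\label{Sch}
A separable exact \CA\ which satisfies the UCT and has a faithful amenable tracial state admits a trace-preserving embedding into a unital simple AF-algebra with a unique tracial state.
\end{thm}

\begin{lem}\label{layer}
Let $J\neq0$ be a separable exact \CA\ which satisfies the UCT, and let $\tau$ be a faithful hyperfinite trace on $J$. There is a countable subgroup $\D_0\subset\R$ with the following property. If $L$ is a stable AF-algebra whose ordered $K_0$-group is a subgroup of $\R$ containing $\D_0$, then there is a monomorphism $j:J\to L$ with $j_*=\tau_*$ on $K_0(J)$.
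\end{lem}

\begin{proof}
Choose positive contractions $h_n$ which generate $J$ as an ideal and satisfy $d_\tau(h_n):=\lim_k\tau(h_n^{1/k})<\infty$. Choose non-zero projections $q_n\in\U$ with $\sum_n d_\tau(h_n){\rm tr}(q_n)<\infty$. The element $\sum_n2^{-n}h_n\otimes q_n$ generates a full hereditary subalgebra $J_0\subset J\otimes\U$ on which $\tau\otimes{\rm tr}$ is bounded, faithful and hyperfinite. By \ref{Sch}, $J_0$ embeds in a trace-preserving way into a unital simple AF-algebra $B_0$ with a suitably scaled trace. By \cite{LB} we obtain trace-preserving maps
$$J\subset J\otimes\U\otimes\K\cong J_0\otimes\K\subset B_0\otimes\K.$$
Let $\D_0$ be the range of the trace on $K_0(B_0)$. The positive homomorphism $K_0(B_0)\to\D_0\subset K_0(L)$ is induced by a homomorphism $B_0\otimes\K\to L$, which is injective by simplicity.
\end{proof}

\begin{df}
A \emph{Cuntz pair} consists of homomorphisms $\Phi,\Phi':Y\to M(K)$ whose difference takes values in $K$. It defines a class in $KK(Y,K)$, and hence a homomorphism $[\Phi,\Phi']:K_0(Y)\to K_0(K)$. These homomorphisms are natural and additive, and $[\Phi,\Phi']+[\Phi',\Phi'']=[\Phi,\Phi'']$. They do not change if $\Phi$ is replaced by a pointwise limit of maps $\ad w\circ\Phi$ with unitaries $w\in1+K$.

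Fix a homomorphism $\Theta:Y\to M(K)$, and write $\Theta$ also for its matrix amplifications. A \emph{perturbation} of $\Theta$ is a map $D:Y\to M_m(K)$ such that $\Theta+D$ is a homomorphism. Put $[D]=[\Theta+D,\Theta]$. We identify $D$ with $D\oplus0:Y\to M_{m+1}(K)$. On an ideal of $Y$ where $\Theta$ vanishes, $D$ is a homomorphism, and $[D]$ restricts to the map it induces.
\end{df}

\begin{lem}\label{KK}
Let $Y$ be separable and satisfy the UCT. Let $\pi$ be a faithful representation of $Y$ on a separable Hilbert space $H$, of infinite multiplicity and with infinite dimensional null space. Let $B_0$ be an AF-algebra with divisible $K_0(B_0)$. Put $L=B_0\otimes\K(H)$ and $\Theta=1\otimes\pi:Y\to M(L)$.

{\rm (1)} Let $\bt:Y\to M_m(M(L)/L)$ be the Busby invariant of a locally split extension whose index map $K_1(Y)\to K_0(L)$ is zero. Then $\bt\oplus\Theta=\ad W\circ\Theta$ modulo $M_{m+1}(L)$ for some unitary $W\in M_{m+1}(M(L))$. In particular $\bt\oplus\Theta$ lifts to a homomorphism.

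{\rm (2)} Every homomorphism $K_0(Y)\to K_0(L)$ is $[D]$ for some perturbation $D$ of $\Theta$.

{\rm (3)} Let $\Phi,\Phi':Y\to M_m(M(L))$ be a Cuntz pair with $[\Phi,\Phi']=0$. There is a continuous path of unitaries $u_r\in1+M_{m+1}(L)$, $r\ge0$, such that $u_0=1$ and $\ad u_r\circ(\Phi\oplus\Theta)\to\Phi'\oplus\Theta$ pointwise.
\end{lem}

\begin{proof}
Since $K_1(L)=0$ and $K_0(L)$ is divisible, the UCT gives $KK_i(Y,L)=\Hom(K_i(Y),K_0(L))$ for $i=0,1$. Since $L$ is nuclear, $\Theta$ is absorbing (\cite{Ka}).

In (1) the extension has a ccp splitting by \ref{exact}(2), and its class is zero. So its sum with $\Theta$ is unitarily equivalent to $\Theta$. Part (2) holds because every $KK$-class is represented by a Cuntz pair whose second entry is a given absorbing representation (\cite{Th}). In (3) the Cuntz pair has zero class in $KK(Y,L)$, and the path is provided by \cite[Theorem 3.8]{DE}. We may start it at $1$ because the unitary group of a unital AF-algebra is connected.
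\end{proof}

The next lemma is a standard application of quasicentral approximate units.

\begin{lem}\label{lift}
Let $A$ and $K$ be separable, let $N$ be an ideal of $K$, and let $\Phi:A\to M(K)$ be a homomorphism. Denote by $\bar\Phi:A\to M(K/N)$ the induced map. Suppose that $u_r\in1+K/N$, $r\geq 0$, is a continuous path of unitaries with $u_0=1$ and $\ad u_r\circ\bar\Phi\to\Psi$ pointwise. Then there are unitaries $w_k\in1+K$ such that $\ad w_k\circ\Phi$ converges pointwise to a lifting of $\Psi$.
\end{lem}

\begin{proof}
Let $v_x\in 1+K/N$, $x\in[0,1]$, be a path of unitaries with $v_0=1$. Let $b_1,\dots,b_l\in M(K)$ satisfy $\|[v_x,\bar b_i]\|<\dt$ for all $x$ and $i$. We claim that $v_1$ has a unitary lifting $w\in1+K$ with $\|[w,b_i]\|<\dt$ for all $i$.

Lift the path to a unitary path $\tilde v$ in $1+K$ starting at $1$. Let $Y=C^*(1,K,b_1,\dots,b_l)$, and let $(e_n)$ be an approximate unit of $N$ which is quasicentral in $Y$. The formula $f\otimes y\mapsto(f(1-e_n)y)_n$ defines a homomorphism $C([0,1],Y)\to\ell^\infty(Y)/c_0(Y)$. It vanishes on $C_0((0,1],N)$, and the image of a function $g$ is represented by a sequence in $g(1)+N$. The commutator $[\tilde v,b_i]$ lies in $C_0((0,1],K)$ and has norm less than $\dt$ modulo $C_0((0,1],N)$. So the image of $\tilde v$ is a unitary represented by elements $z_n\in\tilde v_1+N$ with $\limsup_n\|[z_n,b_i]\|<\dt$. The polar part of $z_n$, for large $n$, proves the claim.

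Now choose increasing finite sets $\mathcal G_k\subset A$ with dense union, and $r_k\nearrow\infty$ such that
$$\|\ad u_r(\bar\Phi(a))-\ad u_{r_k}(\bar\Phi(a))\|<2^{-k}\qquad(a\in\mathcal G_k,\ r\ge r_k).$$
Let $w_1$ be a unitary lifting of $u_{r_1}$. Given a lifting $w_k$ of $u_{r_k}$, apply the claim to the path $u_ru_{r_k}^*$, $r_k\le r\le r_{k+1}$, and to the elements $\ad w_k(\Phi(a))$, $a\in\mathcal G_k$. Put $w_{k+1}=ww_k$. The sequence $\ad w_k\circ\Phi$ is pointwise Cauchy.
\end{proof}

\section{Chains of ideals}

\begin{df}\label{dadm}
Let $A$ be a unital \CA. A \emph{complete chain} is a family $(I_t)_{t\in\mathcal C}$ of distinct ideals, totally ordered by inclusion, which contains $I_0=0$ and $I_\infty=A$ and is closed under intersections and closures of unions. A pair $s<t$ in $\mathcal C$ is a \emph{jump} if no element of $\mathcal C$ lies strictly between $s$ and $t$. The chain is \emph{admissible} if

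(1) every $A/I_t$ satisfies the UCT, and

(2) for every jump $(s,t)$, the ideal $I_t/I_s$ of $A/I_s$ satisfies the UCT and has a faithful, hyperfinite, balanced trace $\tau_t$.
\end{df}

We use the Cuntz semigroup $\Cu(A)$ and its relation $\ll$ of compact containment. Ideals $N$ of $A$ correspond to the hereditary submonoids $\Cu(N)$ which are closed under suprema of increasing sequences. The images of $x$ and $y$ in $\Cu(A/N)$ satisfy $\bar x\le\bar y$ if and only if $x\le y+w$ for some $w\in\Cu(N)$ (\cite{CRS}).

\begin{lem}\label{trace}
Let $A$ be unital, separable, exact and stably finite. Let $I\ne0$ be an ideal such that $A/I$ is stably finite, but $A/N$ is not stably finite for any ideal $N$ with $0\ne N\subsetneq I$. Then $I$ has a faithful balanced trace.
\end{lem}

\begin{proof}
For $x,y\in\Cu(A)$ write $x\preceq y$ if $x+n[1]\le y+n[1]$ for some $n\geq 0$. This is an additive preorder. A unital \CA\ is stably finite if and only if $x\preceq0$ implies $x=0$.

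Let $0\ne z\in\Cu(I)$. Consider the set of $x\in\Cu(A)$ such that each $x'\ll x$ satisfies $x'\preceq kz$ for some $k$. It is a hereditary submonoid closed under increasing suprema, so it is $\Cu(N)$ for an ideal $N\neq 0$. Since $A/I$ is stably finite, $N\subset I$.

Suppose that $\bar x\preceq0$ in $\Cu(A/N)$. Then $x+n[1]\le n[1]+w$ for some $n$ and $w\in\Cu(N)$. If $x'\ll x$, then $x'+n[1]\ll x+n[1]$, so $x'\preceq w'$ for some $w'\ll w$. Hence $x\in\Cu(N)$. Thus $A/N$ is stably finite, and $N=I$.

Let $W$ be the monoid of those $x\in\Cu(I)$ with $x\ll y$ for some $y\in\Cu(I)$. We have shown:
\begin{equation}\label{simple}
\text{for $x\in W$ and $0\ne z\in\Cu(I)$ there is $k$ with $x\preceq kz$.}
\end{equation}

Fix $b\in I_+$ with $0\ne z=[b]\in W$. We claim that $(k+1)z\preceq kz$ fails for every $k$. Otherwise $mz\preceq kz$ for all $m$. Choose $\ep>0$ with $z'=[(b-\ep)_+]\ne0$, and choose $l$ with $z\preceq lz'$. Then $(kl+1)z\preceq klz'$. The class $c=[(\ep-b)_+]$ satisfies $[1]\le z+c$ and $z'+c\le[1]$. Therefore
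$$z+kl[1]\le(kl+1)z+klc\preceq kl(z'+c)\le kl[1].$$
So $z\preceq0$, a contradiction.

Thus $mz\mapsto m$ is $\preceq$-monotone. Since $z$ is an order unit of $(W,\preceq)$, this map extends to an additive $\preceq$-monotone map $d:W\to[0,\infty)$ (\cite{BR}). By (\ref{simple}), $d(x)>0$ for $x\neq0$. Put
$$\lambda(x)=\sup\{d(x'):x'\ll x\}\qquad(x\in\Cu(I)).$$
This is a functional on $\Cu(I)$. It is finite on $W$ and vanishes only at $0$. By \cite{ERS}, $\tau(a)=\int_0^\infty\lambda([(a-r)_+])\,dr$ is a lower semicontinuous $2$-quasitrace on $I$. It is faithful and densely defined. By exactness it is a trace (\cite{Ha}, \cite[Remark 2.29(i)]{BlK}).

Let $v\in M_n(A)$ be a contraction such that $p=1-v^*v$ and $q=1-vv^*$ lie in $M_n(\Ped(I))$. Let $0<r''<r'<\rho<r<1$. The elements $(\rho-p)_+=(v^*v-(1-\rho))_+$ and $(\rho-q)_+=(vv^*-(1-\rho))_+$ have the same Cuntz class $c$. Moreover
$$[(q-r)_+]+c\le n[1]\le[(p-r')_+]+c.$$
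Hence $[(q-r)_+]\preceq[(p-r')_+]$, and so $\lambda([(q-r)_+])\le\lambda([(p-r'')_+])$. Letting $r''\nearrow r$ and integrating over $r$ gives $\tau(q)\le\tau(p)$. By symmetry $\tau$ is balanced.
\end{proof}

\begin{prop}\label{chain1}
Let $A$ be unital, separable, nuclear and stably finite. If all stably finite quotients of $A$ satisfy the UCT, then $A$ has an admissible chain.
\end{prop}

\begin{proof}
Consider the ideals $I$ for which $A/I$ is stably finite, including $I=A$. They are closed under intersections, since $A/\bigcap I_i\subset\prod A/I_i$. They are also closed under closures of increasing unions. Indeed, an isometry over the limit quotient lifts to a left invertible, hence invertible, matrix over some $A/I_i$.

So a maximal chain of such ideals is complete. The UCT for $I_t/I_s$ follows from that for $A/I_s$ and $A/I_t$. At a jump, maximality shows that \ref{trace} applies to $I_t/I_s\subset A/I_s$.
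\end{proof}

\begin{prop}\label{chain2}
Let $A$ be unital, separable, exact and quasidiagonal. If $I/J$ satisfies the UCT for all ideals $J\subset I$ of $A$, then $A$ has an admissible chain.
\end{prop}

\begin{proof}
View $A$ as a unital subalgebra of a norm ultraproduct $\mathcal M=\prod_\omega M_{k_n}$, in such a way that the inclusion has a ucp lifting $(\psi_n)$. The algebra $\mathcal M$ has real rank zero and any two of its projections are comparable. So its ideals $N$ are totally ordered, and the ideals $A\cap N$ form a complete chain.

Let $(s,t)$ be a jump. Let $N^-$ be the largest ideal with $A\cap N^-=I_s$, and $N$ the smallest with $A\cap N=I_t$. No ideal lies strictly between them. Choose a projection $(e_n)$ in $N\setminus N^-$ and let $d_n$ be the rank of $e_n$. A projection of $\mathcal M$ lies in $N$ if and only if its ranks are $O(d_n)$ along $\omega$. It lies in $N^-$ if and only if they are $o(d_n)$. Hence
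$$\tau(x)=\sup_{\dt>0}\lim_\omega d_n^{-1}\Tr((x_n-\dt)_+)\qquad(x=(x_n)\ge0)$$
induces a faithful trace on $N/N^-$, and so on $I_t/I_s$. It is balanced because $v^*v$ and $vv^*$ are unitarily equivalent for every matrix $v$ over $\mathcal M/N^-$.

Let $h\in I_t$ be strictly positive and let $\dt>0$. Let $J_\dt\subset I_t$ be the hereditary subalgebra generated by $(h-\dt)_+$. Some projection $(f_n)\in N\setminus N^-$ acts as a unit on $J_\dt$. The maps $f_n\psi_n(\cdot)f_n$ show that a positive multiple of $\tau|_{J_\dt}$ extends to an amenable tracial state on the unitization of $J_\dt$. So $\tau|_{J_\dt}$ is hyperfinite. The corresponding von Neumann algebras are corners of $\pi_\tau(I_t)''$ whose units increase to $1$ as $\dt\searrow0$. Hence $\tau$ is hyperfinite.
\end{proof}

\begin{df}\label{dsmall}
Let $A$ be unital and separable, with a complete chain. For $t\ne\infty$ fix a unital representation $\pi_t$ of $A$, of infinite multiplicity and with kernel $I_t$, on a separable Hilbert space $H_t$. Let $\pi_\infty$ be the zero representation on $H_\infty=\ell^2$.

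Let $\F\subset A$ be finite and $\ep>0$. A pair $s<t$ with $t\ne\infty$ is \emph{$(\F,\ep)$-small} if there is a ucp map $\gamma:B(H_t)\to B(H_s)$ such that
$$\|\gamma(\pi_t(a))-\pi_s(a)\|<\ep\qquad(a\in\F).$$
A finite set $S\subset\mathcal C$ containing $0$ and $\infty$ is \emph{$(\F,\ep)$-fine} if each pair of consecutive elements of $S$ is a jump or is $(\F,\ep)$-small. In particular, the last two elements of a fine set form a jump.
\end{df}

For $u\le u'\ne\infty$, Arveson's extension theorem gives a ucp map $B(H_u)\to B(H_{u'})$ taking $\pi_u(a)$ to $\pi_{u'}(a)$. So if $(s,t)$ is small and $s\le s'<t'\le t$, then $(s',t')$ is small. Consequently, finite sets containing a fine set are fine.

\begin{lem}\label{fine}
If $A$ is exact, then $(\F,\ep)$-fine sets exist for all $\F$ and $\ep$.
\end{lem}

\begin{proof}
Suppose that $I_t$ is the closure of $\bigcup_{s<t}I_s$. Then $t\ne\infty$, since $A$ is unital. By \ref{exact}(1), the operator system generated by $\pi_t(\F)$ has a ucp lifting $\sigma$ to $A$. For $a\in\F$ we have $\sigma(\pi_t(a))-a\in I_t$. This element has norm less than $\ep$ modulo $I_s$ for all $s<t$ close enough to $t$. Extending $\pi_s\circ\sigma$ to $B(H_t)$ shows that $(s,t)$ is small.

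Suppose next that $s\ne\infty$ is not the lower end of a jump. Then $\bigoplus_{s<t<\infty}\pi_t$ is faithful on $A/I_s$. By \ref{exact}(3), $\pi_s$ is within $\ep$ on $\F$ of a composition of ucp maps $\af:A/I_s\to M_k$ and $\bt:M_k\to B(H_s)$. By \ref{exact}(4), we may take $\af$ to be a compression of finitely many summands $\pi_t$. Then $\af$ factors through $\pi_t$ for some $s<t<\infty$. Extending it to $B(H_t)$ shows that $(s,t)$ is small.

Let $X$ be the set of points which can be reached from $0$ by finitely many jumps and small pairs. By the first paragraph $\sup X\in X$. By the second, $\sup X=\infty$.
\end{proof}

\section{An existence theorem}

\begin{NN}\label{setup}
In this section and up to \ref{Tmain}, $A\neq0$ is a unital separable exact \CA\ with an admissible chain. Fix increasing finite sets of unitaries $\F_n\subset A$ whose union spans a dense subspace, with $1\in\F_1$. Put $\ep_n=4^{-n}$. By \ref{fine}, choose $(\F_n,\ep_n)$-fine sets $S_1\subset S_2\subset\cdots$, and put $T=\bigcup_nS_n$. From now on all indices lie in $T$, and a jump is a jump of $\mathcal C$ with both ends in $T$. A functional on $K_0(A/I_s)$ is applied to $K_0(A/I_u)$, for $u\le s$, through the quotient map.
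\end{NN}

\begin{lem}\label{funct}
There are homomorphisms $f_t:K_0(A/I_s)\to\R$, one for each jump $(s,t)$, such that

{\rm (1)} the composition of $f_t$ with $K_0(I_t/I_s)\to K_0(A/I_s)$ is $(\tau_t)_*$;

{\rm (2)} for $u\in T$ and $x\in K_0(A/I_u)$, only finitely many jumps $(s,t)$ with $s\ge u$ have $f_t(x)\ne0$.
\end{lem}

\begin{proof}
Put $V_u=K_0(A/I_u)\otimes\Q$. By \ref{index} and the six-term exact sequence, $(\tau_t)_*$ defines a functional on $Z_t=\ker(V_s\to V_t)$. Any extension of it to $V_s$ satisfies (1).

Enumerate the pairs $(u,x)$ in (2) as $(u_i,x_i)$. For $v\in T$, let $N_m(v)\subset\Q^m$ consist of those $(\lambda_i)$ such that $\lambda_i=0$ whenever $u_i>v$, and $\sum\lambda_ix_i=0$ in $V_v$. These subspaces increase with $v$. So, for fixed $m$, $N_m(s)=N_m(t)$ for all but finitely many jumps. For such a jump, the span in $V_s$ of $\{x_i:i\le m,\ u_i\le s\}$ meets $Z_t$ only in $0$.

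Enumerate the jumps. For the $n$th jump take the largest $m\in\{0,\dots,n\}$ for which this span meets $Z_t$ only in $0$, and choose $f_t$ to vanish on the span. Then (2) holds.
\end{proof}

\begin{NN}\label{target}
Let $\D\subset\R$ be a countable $\Q$-subspace which contains $1$, the ranges of all $f_t$, and the groups $\D_0$ given by \ref{layer} for all $(I_t/I_s,\tau_t)$. Let
$$G=\bigoplus_{t\in T\setminus\{0\}}\D\,\dt_t,$$
where an element is positive if its non-zero coefficient of largest index is positive. Let $G_t$ be the convex subgroup of elements supported on indices at most $t$. Let $B$ be the unital AF-algebra with ordered $K_0$-group $G$ and $[1_B]=\dt_\infty$. Let $B_t$ be its ideal with $K_0(B_t)=G_t$. Then $B_0=0$, $B_\infty=B$, and $B_s\subsetneq B_t$ for $s<t$. Define
$$\kappa_u:K_0(A/I_u)\to G/G_u,\qquad\kappa_u(x)=\sum_{(s,t)\ {\rm jump},\ s\ge u}f_t(x)\dt_t+G_u.$$
These maps commute with the quotient maps on both sides. For a jump $(s,t)$, the map $\kappa_s$ restricts to $(\tau_t)_*\dt_t$ on $K_0(I_t/I_s)$.

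Put $H=\bigoplus_{u\in T}H_u$ and $\pi=\bigoplus_{u\in T}\pi_u$, and
$$E=B\otimes\K(H),\qquad E_t=B_t\otimes\K(H),\qquad\Theta=1\otimes\pi:A\to M(E).$$
\end{NN}

\begin{NN}\label{KS}
Let $S$ be finite with $S_1\subset S\subset T$. For $u\in T$ define $u^S\in S$ as follows. Put $\infty^S=\infty$. If $s\le u<t$ with $s,t$ consecutive in $S$, put
$$u^S=\begin{cases}s&\text{if $(s,t)$ is a jump (so that $u=s$),}\\ t&\text{otherwise.}\end{cases}$$
Let $K_S$ be the algebra of compact operators on the Hilbert $B$-module
$$\mathcal E_S=\bigoplus_{u\in T}B_{u^S}\otimes H_u.$$
It is a full hereditary subalgebra of $E$, and it is invariant under multiplication by $\Theta(A)$. If $S\subset S'$, then $K_{S'}\subset K_S$.

For $w\in S$ put $K_S^w=K_S/(K_S\cap E_w)\subset E/E_w$. Then $K_0(K_S^w)=G/G_w$. Since $u^S>w$ implies $u\ge w$, the algebra $\Theta(I_w)$ acts as zero on $K_S^w$.

Let $s<t$ be consecutive in $S$. Put $r=t$ if $(s,t)$ is a jump, and $r=s$ otherwise. Then $u^S>s$ if and only if $u\ge r$. Hence $\Theta$ acts on $K_S^s$ through $A/I_r$, and
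\begin{equation}\label{L}
L:=\ker(K_S^s\to K_S^t)=(B_t/B_s)\otimes\K\Big(\bigoplus_{u\ge r}H_u\Big).
\end{equation}
So \ref{KK} applies to $Y=A/I_r$, $L$ and $\Theta$. Note also that $K_0(L)=G_t/G_s$ injects into $K_0(K_S^s)$.
\end{NN}

\begin{df}\label{dcycle}
Let $v\in S$. An \emph{$(S,v)$-cycle} is a perturbation $D:A\to M_m(K_S^v)$ of $\Theta$ whose images $D^w:A\to M_m(K_S^w)$, for $w\in S$ with $w\ge v$, satisfy the following:

(a) $D^w(I_w)=0$;

(b) $[D^w]=\kappa_w$ on $K_0(A/I_w)$;

(c) if $(w,w')$ is a jump with $w'\in S$, then the homomorphism $D^w|_{I_{w'}}$ has kernel $I_w$.

An \emph{$S$-cycle} is an $(S,0)$-cycle.
\end{df}

\begin{lem}\label{descend}
Let $s<t$ be consecutive in $S$. Every $(S,t)$-cycle $D$ lifts, after enlarging $m$, to an $(S,s)$-cycle.
\end{lem}

\begin{proof}
Let $r$ and $L$ be as in \ref{KS}, and put $Y=A/I_r$ and $K=M_m(K_S^s)$. The algebra
$$X=\{(x,a)\in M(K)\oplus Y:x-\Theta(a)\in K\}$$
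is a split extension of $Y$ by $K$. So $X$ is exact, and $K_0(L)\to K_0(X)$ is injective. The cycle $D$ defines a homomorphism $Y\to X/M_m(L)$, $a\mapsto(\Theta(a)+D(a),a)$. Pulling back $X\to X/M_m(L)$ along it gives a locally split extension of $Y$ by $M_m(L)$ with zero index map. By \ref{KK}(1), this extension splits once $D$ is replaced by $D\oplus0$. Thus $D$ lifts to a perturbation $D_1:Y\to M_{m+1}(K_S^s)$.

Suppose that $(s,t)$ is not a jump, so that $Y=A/I_s$. The homomorphism $\kappa_s-[D_1]$ takes values in $G_t/G_s=K_0(L)$. By \ref{KK}(2) it equals $[D_2]$ for a perturbation $D_2$ with values in matrices over $L$. Then $D_1\oplus D_2$ is the required cycle.

Suppose that $(s,t)$ is a jump, so that $Y=A/I_t$. Put $J=I_t/I_s$. The algebra $L$ is simple and stable, with $K_0(L)=\D\dt_t$. By \ref{layer} there is a monomorphism $j:J\to L$ with $j_*=(\tau_t)_*\dt_t$. Let $L_0$ be the hereditary subalgebra generated by $j(J)$. Then $j$ extends to a homomorphism $A/I_s\to M(L_0)\subset M(L_0\otimes\K)$. Also $L_0\otimes\K\cong L$, compatibly with $K_0$. So we may assume that $j$ extends to a homomorphism $\rho:A/I_s\to M(L)$.

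The induced Busby invariant $Y\to M(L)/L$ is locally split, since $A/I_s$ is exact. Its index map is $j_*\circ\partial=0$, by \ref{index}. By \ref{KK}(1) there is a unitary $W\in M_2(M(L))$ such that
$$D_2=W^*(\rho\oplus\Theta)W-\Theta$$
takes values in $M_2(L)$. This is a perturbation on $A/I_s$. On $J$ it equals $W^*(j\oplus0)W$, which is injective and induces $(\tau_t)_*\dt_t$.

The homomorphism $\kappa_s-[D_1]-[D_2]$ on $K_0(A/I_s)$ takes values in $K_0(L)$ and vanishes on the image of $K_0(J)$. So it factors through a subgroup of $K_0(Y)$. By divisibility it extends to $K_0(Y)$. By \ref{KK}(2) the extension is $[D_3]$ for a perturbation $D_3$ of $\Theta$ on $Y$, with values in matrices over $L$. Then $D_1\oplus D_2\oplus D_3$ is the required cycle.
\end{proof}

\begin{lem}\label{refine}
Let $S\subset S'$ and let $D$ be an $S$-cycle. There is an $S'$-cycle $D''$ such that $\Theta+D''$ is a pointwise limit of maps $\ad w\circ(\Theta+D)$, with unitaries $w\in1+M_m(K_S)$ for some $m$.
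\end{lem}

\begin{proof}
By induction we may assume that $S'\setminus S$ is non-empty and lies between two consecutive elements $s<t$ of $S$. Then $(s,t)$ is not a jump, and $K_{S'}^t=K_S^t$. So $D^t$ is an $(S',t)$-cycle. By repeated use of \ref{descend}, it lifts to an $(S',s)$-cycle $D'$.

Regard $D'$ and $D^s$ as maps from $A/I_s$ into $M_m(K_S^s)$. Their difference takes values in $M_m(L)$, where $L$ is given by (\ref{L}) for the set $S$. So $\Theta+D^s$ and $\Theta+D'$ define a Cuntz pair over $L$. The induced map $K_0(A/I_s)\to K_0(L)$ is zero, because its composition with the injection $K_0(L)\to K_0(K_S^s)$ is $\kappa_s-\kappa_s$.

Increase $m$ by one. By \ref{KK}(3) there is a path of unitaries in $1+M_m(L)$, starting at $1$, which asymptotically conjugates $\Theta+D^s$ to $\Theta+D'$. Apply \ref{lift} to $M_m(K_S)$ and its ideal $M_m(K_S\cap E_s)$. We obtain a limit $\Theta+D''$ of conjugates of $\Theta+D$, where $D''$ takes values in $M_m(K_S)$ and lifts $D'$.

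The entries of $D''$ therefore lie in $K_{S'}+(K_S\cap E_s)$. Since $\min\{u^S,s\}\le u^{S'}$ for all $u$, we have $K_S\cap E_s\subset K_{S'}$. So $D''$ takes values in $M_m(K_{S'})$. Conditions (a)--(c) for $w\ge s$ hold because they hold for $D'$. For $w<s$ they hold because they hold for $D$ and are preserved by limits of conjugates.
\end{proof}

The zero map is an $(S_1,\infty)$-cycle. So \ref{descend} and \ref{refine} give the following.

\begin{thm}\label{exist}
There are $S_n$-cycles $D_n$, $n\ge1$, such that $\Theta+D_{n+1}$ is a pointwise limit of conjugates of $\Theta+D_n$ by unitaries in $1+M_{m_n}(K_{S_n})$, for some $m_n$.
\end{thm}

\section{AF-embeddings}

\begin{NN}
Replace each $\pi_u$ by $\pi_u\otimes1$ on $H_u\otimes\ell^2$, which is unitarily equivalent to it. The algebras $M_m(K_S)$ of the last section become corners of $K_S$. Thus an $S$-cycle now takes values in $K_S$, and it vanishes on a direct summand carrying a copy of $\Theta$. Put
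$$Q=\Theta(1),\qquad E^0=(1-Q)E(1-Q)=B\otimes\K(H_\infty).$$
The AF-algebra $E^0$ is contained in every $K_S$.

In \ref{dmark}--\ref{cancel}, $(S,\F,\ep)$ is one of the triples $(S_n,\F_n,\ep_n)$. For $t\in S\setminus\{\infty\}$ put $H^{(t)}=\bigoplus_{u^S=t}H_u$. As the last pair of $S$ is a jump, $Q\mathcal E_S=\bigoplus_{t\neq\infty}B_t\otimes H^{(t)}$. Let $\mathcal R$ be the set of projections $\sum_tp_t\otimes r_t$, where $p_t\in B_t$ is a projection and $r_t$ is a finite rank projection on $H^{(t)}$. It contains an increasing approximate unit of $QK_SQ$.
\end{NN}

\begin{df}\label{dmark}
An \emph{$(S,\F,\ep)$-marker} for a ccp map $\psi:A\to M(K_S)$ consists of a finite dimensional $C^*$-subalgebra $C\subset K_S$ with unit $P$, elements $c_a\in C$ for $a\in\F$, and ucp maps $\bt_t:C\to B(H_t)$ for $t\in S\setminus\{\infty\}$. We require that $\bt_t(C\cap E_t)=0$ and
$$\|P\psi(a)P-c_a\|<\ep,\qquad\|\bt_t(c_a)-\pi_t(a)\|<\ep\qquad(a\in\F).$$
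\end{df}

\begin{lem}\label{mark}
If $D$ is an $S$-cycle, then $\Phi=\Theta+D$ has two $(S,\F,\ep)$-markers with orthogonal units.
\end{lem}

\begin{proof}
We first show, by downward induction on $t\in S$, that the action of $\Phi$ on $K_S^t$ has kernel exactly $I_t$. This is clear for $t=\infty$. Let $t'$ be the successor of $t$ in $S$. If $(t,t')$ is not a jump, the spare copy of $\Theta$ contains $1\otimes\pi_t$ acting on $(B_{t'}/B_t)\otimes H_t$, and the claim follows. If $(t,t')$ is a jump, the kernel lies in $I_{t'}$ by induction, and \ref{dcycle}(c) applies.

Fix $t\ne\infty$ in $S$. Represent $K_S^t$ faithfully and non-degenerately, with infinite multiplicity. By \ref{exact}(3) and (4), there are an isometry $v$ from some $\C^k$ into the representation space and a ucp map $\bt:M_k\to B(H_t)$ with
$$\|\bt(v^*\Phi(a)v)-\pi_t(a)\|<\ep\qquad(a\in\F).$$
If $P$ is far enough along an approximate unit of projections of $K_S$, we may perturb $v$ so that its range lies in the range of $P$. One $P$ serves for all $t$. Put $\bt_t(x)=\bt(v^*xv)$ for $x\in PK_SP$. A unital finite dimensional subalgebra $C\subset PK_SP$ which approximates the elements $P\Phi(a)P$ closely enough now gives a marker.

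Since $G$ is divisible, each minimal projection of $C$ is a sum of two equivalent projections of $K_S$. So $P=P_1+P_2$, where the projection $P_i$ commutes with $C$ and $c\mapsto cP_i$ is injective and takes $C\cap E_t$ onto $CP_i\cap E_t$ for every $t$. The algebras $CP_1$ and $CP_2$ give the two markers.
\end{proof}

The next lemma is where the total order on $G$ is used. Its estimate does not depend on the size of $S$ or of $R$.

\begin{lem}\label{room}
Suppose that $\psi$ has an $(S,\F,\ep)$-marker with unit $P$. For every $R\in\mathcal R$ there is $y\in K_S$ such that $y^*y=R$, $yy^*\le P$ and
$$\|y^*\psi(a)y-R\Theta(a)R\|<3\ep\qquad(a\in\F).$$
\end{lem}

\begin{proof}
Let $t\in S\setminus\{\infty\}$, and let $\pi^{(t)}$ be the restriction of $\pi$ to $H^{(t)}$. If $H^{(t)}\neq0$, then either $\pi^{(t)}=\pi_t$, or $\pi^{(t)}$ factors through $A/I_s$ for a small pair $(s,t)$. In both cases there is a ucp map $\gamma_t:B(H_t)\to B(H^{(t)})$ with $\|\gamma_t(\pi_t(a))-\pi^{(t)}(a)\|<\ep$ for $a\in\F$.

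Write $R=\sum_tp_t\otimes r_t$, omitting zero terms. Write $C=\bigoplus_jM_{k_j}$, with matrix units $e^j_{il}$, and let $J_t=\{j:[e^j_{11}]\notin G_t\}$. The map $\Omega_t=r_t\gamma_t\bt_t(\cdot)r_t$ vanishes on the summands with $j\notin J_t$. By Stinespring's theorem there are an integer $m$ and isometries
$$v_t:r_tH\to X_t:=\bigoplus_{j\in J_t}\C^{k_j}\otimes\C^m$$
such that $\Omega_t$ is the compression by $v_t$ of the natural representation of $C$ on $X_t$.

A positive element of $G$ outside $G_t$ exceeds every element of $G_t$. Since $[p_t]\in G_t$, we obtain
$$[e^j_{11}]\ge m\sum_{t:\ j\in J_t}[p_t]\qquad\text{for each }j.$$
So there are mutually orthogonal vectors $\xi_{j,t,l}\in e^j_{11}\mathcal E_S$, for $j\in J_t$ and $1\le l\le m$, with $\langle\xi_{j,t,l},\xi_{j,t,l}\rangle=p_t$. In terms of the standard basis $(\zeta_{j,i,l})$ of $X_t$, define
$$Z_t:p_tB\otimes X_t\to P\mathcal E_S,\qquad b\otimes\zeta_{j,i,l}\mapsto e^j_{i1}\xi_{j,t,l}\,b.$$
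These maps are isometric, intertwine the actions of $C$, and have mutually orthogonal ranges. Put $y=\sum_tZ_t(p_t\otimes v_t)$. Then $y^*cy=\sum_tp_t\otimes\Omega_t(c)$ for $c\in C$. In particular $y^*y=R$. Finally, $y^*\psi(a)y$ is within $\ep$ of $y^*c_ay$, which is within $2\ep$ of $R\Theta(a)R$.
\end{proof}

\begin{lem}\label{subtract}
Let $D$ be an $S$-cycle and $\Phi=\Theta+D$. There are a unitary $U\in1+K_S$ and a ccp map $\phi:A\to E^0$, which has an $(S,\F,\ep)$-marker contained in $E^0$, such that
\begin{align*}
\|U^*\Phi(a)U-(\phi(a)+\Theta(a))\|&<5\sqrt\ep,\\
\|\phi(ab)-\phi(a)\phi(b)\|&\le3\sqrt\ep\,\|b\|
\end{align*}
for all $a\in\F$ and $b\in A$.
\end{lem}

\begin{proof}
Let $P_1$ and $P_2$ be the units of the markers in \ref{mark}. Let $(e_i)$ be an approximate unit of $QK_SQ$ which is quasicentral for $\Theta(A)$ and is chosen from the convex hull of an increasing approximate unit in $\mathcal R$. Then $e_i=R_ie_iR_i$ for some $R_i\in\mathcal R$. Let $y_i$ be given by \ref{room} for $\Phi$, $P_1$ and $R_i$. Put
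$$V_i=y_ie_i^{1/2}+(Q-e_i)^{1/2}.$$
Then $V_i=V_iQ$ and $V_i-Q\in K_S$.

For each $x\in K_S$ we have $x(Q-e_i)^{1/2}\to0$. Apply this to the fixed elements $P_1$, $P_2$, $P_1\Phi(a)$, $P_1\Phi(a)^*$ and $D(a)$, and use $y_i=P_1y_i$. We get $V_i^*V_i\to Q$ and $P_2V_i\to0$. We also get that, up to terms tending to zero,
$$V_i^*\Phi(a)V_i=e_i^{1/2}y_i^*\Phi(a)y_ie_i^{1/2}+(Q-e_i)^{1/2}\Theta(a)(Q-e_i)^{1/2}.$$
By quasicentrality, $\limsup_i\|V_i^*\Phi(a)V_i-\Theta(a)\|\le3\ep$ for $a\in\F$.

Choose projections $R_i'\in K_S$, commuting with $Q$, such that
$$\|(V_i-Q)-R_i'(V_i-Q)R_i'\|\to0.$$
Then $R_i'V_iR_i'$ is asymptotically a partial isometry with initial projection $QR_i'$ in the unital AF-algebra $R_i'K_SR_i'$. By cancellation of projections, partial isometries in this algebra extend to unitaries. Adding $1-R_i'$ gives unitaries $U_i\in1+K_S$ with $U_iQ-V_i\to0$. Since $P_2U_iQ\to0$, a perturbation tending to zero arranges that $U_i^*P_2U_i\le1-Q$.

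Fix a large $i$ and put $U=U_i$. Then $\|QU^*\Phi(a)UQ-\Theta(a)\|<4\ep$ for $a\in\F$. Here $\Theta(a)$ is a unitary in the corner defined by $Q$, and $U^*\Phi(a)U$ is a contraction. So both off-diagonal corners of $U^*\Phi(a)U$ have norm at most $\sqrt{8\ep}$. Put
$$\phi(b)=(1-Q)U^*\Phi(b)U(1-Q)\qquad(b\in A).$$
This lies in $E^0$ because $U^*\Phi(b)U-\Theta(b)\in K_S$. The two estimates follow, as $\ep\le1/4$. The second marker, conjugated by $U^*$, is a marker for $\phi$ in $E^0$.
\end{proof}

\begin{lem}\label{cancel}
Let $\phi,\psi,\eta:A\to E^0$ be ccp maps, and suppose that $\eta$ has an $(S,\F,\ep)$-marker in $E^0$. Suppose that a unitary $W\in1+K_S$ satisfies
$$\|\ad W(\phi(a)+\Theta(a))-(\psi(a)+\Theta(a))\|<\dt\qquad(a\in\F).$$
Then there is a unitary $W'\in1+M_2(E^0)$ with
$$\|\ad W'(\phi(a)\oplus\eta(a))-\psi(a)\oplus\eta(a)\|<\dt+11\sqrt\ep\qquad(a\in\F).$$
\end{lem}

\begin{proof}
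After a small perturbation, $W=1+k$ with $k=(1-Q+R_0)k(1-Q+R_0)$ for some $R_0\in\mathcal R$. Choose $R\ge R_0$ in $\mathcal R$ with
$$\|R_0-R_0\Theta(a)^*R\Theta(a)R_0\|<\ep/2\qquad(a\in\F\cup\F^*).$$
Let $y$ be given by \ref{room} for $\eta$ and $R$. The estimate there holds for $a\in\F^*$ too, by taking adjoints. For $a\in\F\cup\F^*$, expanding the square gives
\begin{equation}\label{intertw}
\|\eta(a)yR_0-y\Theta(a)R_0\|^2\le2\,\|R_0-R_0\Theta(a)^*y^*\eta(a)yR_0\|<7\ep.
\end{equation}

Let $Y$ be the column with entries $1-Q$ and $y$. Then $Y^*Y=1-Q+R$ and $YkY^*\in M_2(E^0)$. So $W'=1+YkY^*$ is a unitary. Let $a\in\F$. By (\ref{intertw}) and $\|k\|\le2$,
\begin{align*}
\|(\psi(a)\oplus\eta(a))Yk-Y(\psi(a)+\Theta(a))k\|&\le2\sqrt{7\ep},\\
\|kY^*(\phi(a)\oplus\eta(a))-k(\phi(a)+\Theta(a))Y^*\|&\le2\sqrt{7\ep}.
\end{align*}
Also $Y(\phi(a)-\psi(a))Y^*=(\phi(a)-\psi(a))\oplus0$. Hence
$$W'(\phi(a)\oplus\eta(a))-(\psi(a)\oplus\eta(a))W'$$
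is within $4\sqrt{7\ep}<11\sqrt\ep$ of
$$Y\big[W(\phi(a)+\Theta(a))-(\psi(a)+\Theta(a))W\big]Y^*,$$
which has norm less than $\dt$.
\end{proof}

\begin{thm}\label{Tmain}
A unital separable exact \CA\ with an admissible chain can be embedded into an AF-algebra with totally ordered $K_0$-group.
\end{thm}

\begin{proof}
Take the cycles $D_n$ of \ref{exist}. Let $U_n$ and $\phi_n:A\to E^0$ be given by \ref{subtract} for $D_n$ and $(S_n,\F_n,\ep_n)$. Choose a unitary $w\in1+K_{S_n}$ which conjugates $\Theta+D_n$ to within $\sqrt{\ep_n}$ of $\Theta+D_{n+1}$ on $\F_n$. Then $W=U_{n+1}^*wU_n$ lies in $1+K_{S_n}$, and
$$\|\ad W(\phi_n(a)+\Theta(a))-(\phi_{n+1}(a)+\Theta(a))\|<10\sqrt{\ep_n}\qquad(a\in\F_n).$$

Both $\phi_n$ and $\phi_{n+1}$ have $(S_n,\F_n,\ep_n)$-markers in $E^0$. Apply \ref{cancel} with $\eta=\phi_n$, and again with $\eta=\phi_{n+1}$. Up to unitary conjugation and an error of $21\sqrt{\ep_n}$ on $\F_n$, the first application takes $\phi_n\oplus\phi_n$ to $\phi_{n+1}\oplus\phi_n$. The second takes $\phi_n\oplus\phi_{n+1}$ to $\phi_{n+1}\oplus\phi_{n+1}$. Using the flip in between, we see that a unitary multiplier of $M_2(E^0)$ conjugates $\phi_n\oplus\phi_n$ to within $42\cdot2^{-n}$ of $\phi_{n+1}\oplus\phi_{n+1}$ on $\F_n$.

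It follows that suitable unitary conjugates of the ccp maps $\phi_n\oplus\phi_n$ converge on $\bigcup_n\F_n$, and hence on $A$. By \ref{subtract}, the limit is a homomorphism $\phi:A\to M_2(E^0)$.

Let $a=\sum\lambda_ia_i$ with $a_i\in\F_m$. For $n\ge m$, the map $\bt_0$ in the marker of $\phi_n$ shows that
$$\|\phi_n(a)\|\ge\|\pi_0(a)\|-2\ep_n\sum|\lambda_i|.$$
Since $\pi_0$ is faithful, $\phi$ is isometric. Finally, $K_0(M_2(E^0))=G$.
\end{proof}

\begin{thm}\label{Tnuc}
Let $A$ be a separable nuclear \CA\ whose stably finite quotients satisfy the UCT. Then the following are equivalent:

{\rm (1)} $A$ can be embedded into an AF-algebra;

{\rm (2)} $A$ is quasidiagonal;

{\rm (3)} $A$ is stably finite.
\end{thm}

\begin{proof}
Only (3)$\Rightarrow$(1) needs proof. A quotient of the unitization of $A$ is a quotient of $A$ or the unitization of one. So we may assume that $A$ is unital. Apply \ref{chain1} and \ref{Tmain}.
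\end{proof}

\begin{thm}\label{Texact}
Let $A$ be a separable exact \CA\ such that $I/J$ satisfies the UCT for all ideals $J\subset I$ of $A$. Then $A$ can be embedded into an AF-algebra if and only if it is quasidiagonal.
\end{thm}

\begin{proof}
Exactness, quasidiagonality and the hypothesis on subquotients pass to the unitization. Apply \ref{chain2} and \ref{Tmain}.
\end{proof}

Quotients of type I algebras are of type I, so \ref{Tnuc} gives the following.

\begin{cor}
Every separable stably finite type I \CA\ can be embedded into an AF-algebra.
\end{cor}

\section{Crossed products of AH-algebras by amenable groups}

\begin{thm}\label{Tcross}
Let $A$ be an AH-algebra or, more generally, a separable nuclear \CA\ all of whose quotients satisfy the UCT. Let $\af$ be an action of a countable amenable group $\Gamma$ on $A$. Then the following are equivalent:

{\rm (1)} $A\rtimes_\af\Gamma$ can be embedded into an AF-algebra;

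{\rm (2)} $A\rtimes_\af\Gamma$ is quasidiagonal;

{\rm (3)} $A\rtimes_\af\Gamma$ is stably finite.
\end{thm}

\begin{proof}
Quotients of an AH-algebra are inductive limits of type I algebras, so they satisfy the UCT.

Assume (3). We enlarge the action in order to control the ideals, much as the shift on $\U$ is used in \cite{Bn1} and \cite{L1}. Choose a free action of $\Gamma$ on a zero-dimensional compact metrizable space $Z$ (\cite{HM}). Passing to a minimal subsystem, we may assume that $Z$ has an invariant probability measure of full support. By \cite[Theorem C]{S1}, $C(Z)\rtimes\Gamma$ embeds into a unital AF-algebra $F$. For the diagonal action we have
$$A\rtimes\Gamma\subset(A\otimes C(Z))\rtimes\Gamma\subset(A\rtimes\Gamma)\otimes(C(Z)\rtimes\Gamma)\subset(A\rtimes\Gamma)\otimes F.$$
The last algebra is an inductive limit of finite sums of matrix algebras over $A\rtimes\Gamma$, so it is stably finite. By \ref{Tnuc}, it suffices to show that all quotients of the nuclear algebra $(A\otimes C(Z))\rtimes\Gamma$ satisfy the UCT.

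The group $\Gamma$ is amenable and acts freely on the spectrum of $A\otimes C(Z)$. By \cite{Si}, every quotient therefore has the form $Y\rtimes\Gamma$, where $Y$ is the quotient of $A\otimes C(Z)$ by an invariant ideal. By \cite{HK} and \cite[Section 9]{MN}, $Y\rtimes\Gamma$ satisfies the UCT if $Y\rtimes\Lambda$ does for every finite subgroup $\Lambda\subset\Gamma$.

The free action of such a $\Lambda$ on $Z$ has a clopen fundamental domain $Z_0$. Hence $Y\rtimes\Lambda\cong M_{|\Lambda|}(1_{Z_0}Y)$. The algebra $1_{Z_0}Y$ is a quotient of $A\otimes C(Z_0)$. It is thus an inductive limit of finite direct sums of quotients of $A$, and it satisfies the UCT.
\end{proof}

\begin{rem}
If $A$ has a faithful $\af$-invariant tracial state, then so does $A\otimes C(Z)$. In that case the UCT computation above and \ref{Sch} embed $A\rtimes_\af\Gamma$ into a unital simple AF-algebra, which contains the main theorem of \cite{L1}. The new content of \ref{Tcross} is the case where there is no such trace. For $\Gamma=\Z$ and $A$ an AH-algebra of real rank zero, it shows that the criterion for quasidiagonality in \cite{RaS} is also a criterion for AF-embeddability.
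\end{rem}

\begin{cor}
Let $\Z^d$ act on a compact metric space $X$. Then $C(X)\rtimes\Z^d$ can be embedded into an AF-algebra if and only if it is stably finite.
\end{cor}

\begin{cor}\label{Cantor}
Let $\sigma_1,\sigma_2$ be commuting homeomorphisms of a zero-dimensional compact metric space $X$. Then $C(X)\rtimes\Z^2$ can be embedded into an AF-algebra if and only if no non-zero function $f\ge0$ has the form
$$f=g_1-g_1\circ\sigma_1+g_2-g_2\circ\sigma_2,\qquad g_1,g_2\in C(X,\Z).$$
\end{cor}

\begin{proof}
Call functions of this form coboundaries. A non-zero coboundary $f\ge0$ gives a non-zero projection with zero class in $K_0(C(X)\rtimes\Z^2)$. This rules out an AF-embedding.

Conversely, suppose that there is no AF-embedding. By \ref{Tcross} the crossed product is not stably finite. So some non-zero projection $p\in M_n(C(X)\rtimes\Z^2)$ has zero $K_0$-class. Let $h\in C(X)_+$ be the canonical conditional expectation of the sum of the diagonal entries of $p$. Let $O$ be the union of the translates of $\{h>0\}$. Then $p\in M_n(C_0(O)\rtimes\Z^2)$. A projection in the closure of an increasing union of ideals lies in one of them. Hence $O$ is the union of the translates of a compact open set $V$.

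Two applications of the Pimsner--Voiculescu sequence give an exact sequence
$$0\to C_c(O,\Z)_{\Z^2}\to K_0(C_0(O)\rtimes\Z^2)\to C_c(O,\Z)^{\Z^2}\to0,$$
with coinvariants on the left and invariants on the right. It is natural for the inclusion $O\subset X$, which is injective on the right-hand terms. So $[p]$ is the class of some $f\in C_c(O,\Z)$, and $f$ is a coboundary on $X$. For every non-zero invariant Radon measure $\mu$ on $O$, the associated trace gives $\int f\,d\mu=\int h\,d\mu>0$.

Preorder $C_c(O,\Q)_{\Z^2}$ by the classes of non-negative functions. Then $[1_V]$ is an order unit, and positive functionals are invariant Radon measures. If no positive rational $r$ satisfied $[f]\ge r[1_V]$, the Hahn--Banach theorem would give a non-zero positive functional which is at most $0$ on $[f]$. So such an $r$ exists. Clearing denominators, a positive multiple of $f$ differs by a coboundary from a non-zero, non-negative, integer-valued function. That function is a coboundary on $X$.
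\end{proof}

\section{The role of the UCT}

By \ref{Tnuc}, if all separable nuclear \CA s satisfy the UCT, then all the stably finite ones are AF-embeddable. We end with a partial converse.

\begin{thm}\label{Tconv}
Suppose that every separable nuclear stably finite \CA\ can be embedded into an AF-algebra. Then, for every separable nuclear \CA\ $A$ and every AF-algebra $B$ with divisible $K_0(B)$, the natural maps
$$KK_i(A,B)\to\Hom(K_i(A),K_0(B)),\qquad i=0,1,$$
are bijective.
\end{thm}

\begin{proof}
Choose a separable commutative \CA\ $A_0$ and a class in $KK(A_0,A)$ which induces an isomorphism on $K$-theory (\cite{RS}). Represent this class by an extension $0\to A\otimes\K\to N\to C_0(\R)\otimes A_0\to0$. Then $N$ is nuclear and $K_*(N)=0$. By the six-term sequence and the UCT for $A_0$, it suffices to show that $KK_*(N,B)=0$. Using suspensions, it suffices to show that $KK_1(N,B)=0$ for every separable nuclear $N$ with $K_*(N)=0$.

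Replacing $N$ by $C_0(\R^2)\otimes N$, we may assume that $N$ is stably finite. The $KK$-class of $B$ depends only on the $\Q$-vector space $K_0(B)$. So we may assume that $B$ is stable and that $K_0(B)$ is totally ordered.

Let $\xi\in KK_1(N,B)$ be represented by $0\to B\to Y\to N\to0$. An isometry $v$ in a matrix algebra over the unitization of $Y$ is a unitary modulo $B$. So $1-vv^*$ is a projection over $B$ whose class comes from $K_1(N)=0$, and hence $1-vv^*=0$. Thus $Y$ is nuclear and stably finite. By hypothesis it embeds into an AF-algebra $B'$, and we may assume that $B'\cong B'\otimes\U$.

The inclusion $\iota:B\to B'$ factors through $Y$, so $\iota_*\xi=0$. On the other hand, $\iota$ is injective on $K_0(B)$, because this group is totally ordered and non-zero projections in $B'$ have non-zero classes. An injection of $\Q$-vector spaces has a left inverse. By the UCT for AF-algebras, $\iota$ then has a left inverse in $KK$. Therefore $\xi=0$.
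\end{proof}

\begin{rem}
The conclusion of \ref{Tconv} is a special case of the UCT problem, and as far as we know it is open even for $B=\U$ (see the discussion of the UCT in \cite{STW}). We do not know whether it is equivalent to the hypothesis of \ref{Tconv}. Note also that \ref{Tnuc} and \ref{Texact} do not contain the theorems of \cite{Ga} and \cite{S1}. The former needs no UCT, and the latter, which we have used, needs it only for the algebra itself.
\end{rem}

\end{document}
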